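\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\operatorname{avg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\pf}{\noindent{\it Proof}: }

\title{\bf On generalized hydrodynamics of the quantum Toda chain}
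\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\renewcommand{\abstractname}{}
\begin{abstract}
\noindent{\bf Abstract}. We derive generalized hydrodynamics of the open
quantum Toda chain from the Schr\"odinger equation. The Euler scale limit is
obtained for all times and for initial states that need not be in local
equilibrium. The main tool is the dual Hamiltonian of the Toda chain, acting
on the spectral variables of Whittaker functions. It locates a quasiparticle
leaving a block of $\ell$ sites up to an error of order $\log\ell$, and this
determines the macroscopic currents.
\end{abstract}

\section*{Introduction}

In \cite{CDY}, \cite{BCDF} a large scale description of quantum integrable
systems, now called generalized hydrodynamics, was put forward. For the
quantum Toda chain it was worked out in \cite{BCM}, \cite{Sp}. Let $u$ be the
macroscopic particle label, $X(t,u)$ the macroscopic position and
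$\rho(t,u,\la)$ the local probability density of rapidities. The prediction is
\begin{equation}\label{GHD}
\begin{gathered}
\partial_tX=\int\la\,\rho\,d\la,\qquad
\partial_t\rho+\partial_u(w\rho)=0,\\
(\partial_uX)\,w(\la)=\la-\partial_tX+
\int K(\la-\mu)\bigl(w(\mu)-w(\la)\bigr)\rho(\mu)\,d\mu,
\end{gathered}
\end{equation}
where
$$
K(\la)=\psi(1+\imath\la)+\psi(1-\imath\la),\qquad \psi=\Gamma'/\Gamma .
$$
The last equation in \eqref{GHD} is the collision rate ansatz for the
effective velocity $\partial_tX+w\,\partial_uX$. The usual derivation assumes
that local equilibrium propagates. It also relies on Sutherland's asymptotic
Bethe ansatz \cite{Su}, since the eigenfunctions of the chain are not finite
sums of plane waves.

Equations of this type have been proved for classical hard rods \cite{BDS}
and for the box-ball system \cite{CS}. For the classical Toda lattice, the
continuum limit with slowly varying data was found in \cite{DM}, and the
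effective velocities in thermal equilibrium were established by Aggarwal
\cite{A}. On the quantum side, mean currents in Bethe eigenstates of spin
chains were computed in \cite{BPP}. We know of no earlier derivation of
\eqref{GHD} from the dynamics of the quantum Toda chain.

In this paper we give such a derivation (see Theorem \ref{main}). We assume
moment bounds and a law of large numbers at time zero, with bounded $X$ and
exponentially decaying rapidity distribution. We obtain a law of large numbers
at every Euler time. The limit is described by free transport in the
coordinates of Doyon, Spohn and Yoshimura \cite{DSY}. This description covers
discontinuous data and either sign of the stretch $\partial_uX$, and it reduces
to \eqref{GHD} for regular solutions.

The proof rests on the dual Hamiltonians \cite{KL}, \cite{B}, which express
multiplication by $e^{x_\ell}$ and $e^{-x_1}$ as difference operators in the
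rapidities. After a shift of contours by $\imath/2$ they become manifestly
positive. From this we deduce a balance law for a block of $\ell$ sites with an
error of order $\log\ell$, and a quantum form of the positivity of the Lyapunov
exponent. The balance law evaluates bilinear combinations of charges and
currents of the kind studied in \cite{SZ}. The positivity gives uniqueness of
the limit by a convexity argument going back to Lax and Levermore \cite{LL}.

Let us point out that the theorem concerns positions and conserved charges. We
do not prove that local states converge to generalized Gibbs states. The
hypotheses are checked below for an explicit family of inhomogeneous states,
which includes domain walls.

The plan is the following. Section 1 collects the facts on the Toda chain and
Whittaker functions that we need. In Section 2 the dual Hamiltonians are used
to analyze the ends of a block. In Section 3 we introduce macroscopic states
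and formulate the hydrodynamic limit. Section 4 contains its proof.

\section{Toda chain and Whittaker functions}

In this section we fix notation and recall how the open chain is diagonalized.
The Hamiltonian is
\begin{equation}
H=\frac12\sum_{j=1}^Np_j^2+\sum_{j=1}^{N-1}a_j^2,\qquad
p_j=-\imath\frac{\partial}{\partial x_j},\quad a_j=e^{-r_j/2},\quad
r_j=x_{j+1}-x_j .
\end{equation}
Other values of the coupling and of the Planck constant reduce to this case by
a shift $x_j\to x_j+cj$ and a rescaling of time. Wave functions may take values
in an auxiliary Hilbert space, so that mixed states are included. Scalar
products are antilinear in the first argument.

Let $\CD$ be the Fr\'echet space of functions $\Psi$ such that
$x^\alpha a^\beta p^\gamma\Psi\in L^2$ for all multi-indices. The subspace
$C_c^\infty$ is dense in $\CD$, and $e^{-\imath tH}$ acts smoothly on $\CD$.
Indeed, $-H$ is a Laplacian for the solvable Lie group generated by $p_j,a_j$.
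By Nelson's theorem \cite{N} the seminorms $\|H^m\Psi\|$ and
$\|a^\beta p^\gamma\Psi\|$ therefore define the same space. Powers of $x$ are
then added by induction, using Duhamel's formula and $\imath[H,x_j]=p_j$.

For an interval of sites $I=[b,c]$ let $H_I$ be the Hamiltonian of the open
chain on $I$. Put
$$
A_{\emptyset}=1,\qquad A_{[b,b]}(z)=z-p_b,\qquad
A_{[b,c]}(z)=(z-p_c)A_{[b,c-1]}(z)-a_{c-1}^2A_{[b,c-2]}(z).
$$
The coefficients of $A_I(z)$ commute. Its roots $\la_1,\dots,\la_{|I|}$ are
the {\it rapidities} of $I$. For a polynomial $g$ the charge
$Q_g(I)=\sum_kg(\la_k)$ is a polynomial in these coefficients; for example
$Q_{\la^2}(I)=2H_I$. If $p_j$ and $a_j$ are given degree one, then
$Q_{\la^n}(I)$ has degree $n$. Its leading symbol is ${\rm tr}\,\CL^n$, where
$\CL$ is the Jacobi matrix with diagonal entries $p_j$ and off-diagonal entries
$a_j$.

\begin{lem}\label{local}
One has $Q_g(I)=\sum_{I'\subset I}\kappa_g(I')$, the sum being over
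subintervals. Here $\kappa_g[b,c]$ is a polynomial of degree at most $\deg g$
in $p_b,\dots,p_c,a_b,\dots,a_{c-1}$. It is divisible by
$a_b^2\cdots a_{c-1}^2$, and so vanishes for $2(c-b)>\deg g$.
\end{lem}

\pf Put $\kappa_g[b,b]=g(p_b)$ and, for $b<c$,
$$
\kappa_g[b,c]=Q_g[b,c]-Q_g[b+1,c]-Q_g[b,c-1]+Q_g[b+1,c-1].
$$
In the algebra generated by the $p_k$ and $a_k^2$, the multiples of $a_j^2$
form a two-sided ideal. Modulo this ideal
$A_{[b,c]}=A_{[b,j]}A_{[j+1,c]}$ for $b\le j<c$. Hence $Q_g$ is additive
across the bond $j$, and $\kappa_g[b,c]$ lies in the ideal $\Box$

Define densities and currents by
$$
q_{g,j}=Q_g[1,j]-Q_g[1,j-1],\qquad J_{g,j}=-\imath\bigl[H,Q_g[1,j]\bigr].
$$
They involve only sites within distance $\deg g$ of $j$. The current $J_{g,j}$
is divisible by $a_j^2$, and $J_{g,0}=J_{g,N}=0$. For $I=[b,c]\subset[2,N-1]$
we have
\begin{equation}\label{Jpm}
\imath[H,Q_g(I)]=J^-_g(I)-J^+_g(I),\qquad
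J_g^-(I)=\imath[a_{b-1}^2,Q_g(I)],\quad J^+_g(I)=-\imath[a_c^2,Q_g(I)].
\end{equation}
If $|I|>\deg g$, then $J_g^+(I)=J_{g,c}$ and $J_g^-(I)=\imath[H,Q_g[b,N]]$.

Now consider a chain of $\ell$ sites. We write $\la_{jk}=\la_j-\la_k$, denote
the standard basis vectors by $\ee_j$, and put ${\bf 1}=\sum\ee_j$. The
Whittaker functions are given by $W_\la(x)=e^{\imath\la x}$ for $\ell=1$ and by
Givental's recursion \cite{Gi}, \cite{GKLO}
$$
W_\la(x)=\int_{\R^{\ell-1}}\exp\Bigl(\imath\la_\ell\bigl(\textstyle\sum x_j-\sum y_j\bigr)
-\sum_{j<\ell}(e^{x_j-y_j}+e^{y_j-x_{j+1}})\Bigr)
W_{\la_1,\dots,\la_{\ell-1}}(y)\,dy .
$$

\begin{prop}\label{whit}
1. The function $W_\la$ is entire and symmetric in $\la$, and
$$
A_{[1,\ell]}(z)W_\la=\prod_k(z-\la_k)\,W_\la,\qquad
W_{\la+s{\bf 1}}=e^{\imath s\sum x_j}W_\la .
$$
2. The transform $\hat\Psi(\la)=\int W_{-\la}(x)\Psi(x)\,dx$ is unitary from
$L^2(\R^\ell)$ onto the symmetric functions in $L^2(s_\ell\,d\la)$, where
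$$
s_\ell(\la)=\frac1{(2\pi)^\ell\ell!}\prod_{j<k}\frac1{|\Gamma(\imath\la_{jk})|^2}
=\frac1{(2\pi)^\ell\ell!}\prod_{j<k}\frac{\la_{jk}\sinh\pi\la_{jk}}{\pi}.
$$
3. The dual equations hold:
\begin{equation}\label{dual}
e^{x_\ell}W_\la=\sum_j\frac{W_{\la-\imath\ee_j}}{\prod_{k\ne j}(\imath\la_{jk})},
\qquad
e^{-x_1}W_\la=\sum_j\frac{W_{\la+\imath\ee_j}}{\prod_{k\ne j}(-\imath\la_{jk})}.
\end{equation}
4. For $\Psi\in C_c^\infty$, any $m$, and bounded $\Im\la$,
\begin{equation}\label{decay}
|\hat\Psi(\la)|\le C(1+|\la|)^{-m}
\exp\Bigl(-\frac\pi2\sum_{j<k}|\Re\la_{jk}|\Bigr).
\end{equation}
\end{prop}

\pf For statement 1 see \cite{KL}, \cite{GKLO}; for 2 see \cite{STS},
\cite{Ko}; for 3 see \cite{KL}, \cite{B}.

To prove 4 it suffices to bound $W_\la(x)$, locally uniformly in $x$, by the
exponential in \eqref{decay} times some power of $1+|\la|$. One then applies
powers of the Hamiltonian to $\Psi$. Up to an elementary factor bounded in tubes,
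$W_\la$ equals $\prod_{j<k}\Gamma(\frac12+\imath\la_{jk})$ times the Jacquet
integral (see \cite{IS}). This integral converges absolutely when
$\Re(\imath\la_{jk})>0$ for $j<k$. Stirling's formula and symmetry thus give
the bound when the numbers $\Im\la_j$ stay apart. In general, apply the maximum
principle to $e^{-\zeta^2}W_{\la+\zeta(1,2,\dots,\ell)}(x)$ in a wide horizontal
strip, where $W$ is bounded by Givental's formula $\Box$

By statement 2 the rapidities of an interval, listed in increasing order, are
commuting self-adjoint operators. All contour shifts below are justified by
\eqref{decay}.

\section{Dual Hamiltonians and the ends of a block}

In this section $I=[b,c]\subset[2,N-1]$ is a block of $\ell\ge2$ sites. The
Whittaker transform is taken in the coordinates of $I$, the other coordinates
being parameters. We put
$$
x_-=x_b,\quad x_+=x_c,\qquad a_-=a_{b-1},\quad a_+=a_c,\qquad
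\bar x=\ell^{-1}\textstyle\sum_{j\in I}x_j .
$$

\subsection{Two positivity estimates}

Let $\mathfrak H$ be the $L^2$ space on $\R^\ell$ with the measure
$(2\pi\ell)^{-1}s_{\ell-1}(\la_2,\dots,\la_\ell)\,d\la$. On it consider the
self-adjoint operator $\theta=\imath\partial/\partial\la_1$, so that
$e^{\zeta\theta}$ shifts $\la_1$ by $\imath\zeta$. For $\Psi\in C_c^\infty$ define
$$
U_\pm\Psi=\frac{\hat\Psi}{\prod_{k\ge2}\Gamma(\mp\imath\la_{1k})},\qquad
V_\pm=\sqrt\ell\;e^{\pm\theta/2}\,U_\pm\,e^{\mp x_\pm/2}.
$$
By Proposition \ref{whit} the maps $U_\pm$ extend to isometries into
$\mathfrak H$.

\begin{prop}\label{wall}
The maps $V_\pm$ are isometric, and for $\Psi\in C_c^\infty$
\begin{equation}\label{walleq}
\|(\theta V_\pm-V_\pm x_\pm)\Psi\|\le e\,(2+\log\ell)\,\|\Psi\| .
\end{equation}
\end{prop}

\pf We treat the upper sign, the other case being its mirror image. By
\eqref{dual} the transform of $e^{x_+}\Psi$ is $\sum_jT_j\hat\Psi$, where
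$$
T_j\hat\Psi=\frac{\hat\Psi(\la+\imath\ee_j)}{\prod_{k\ne j}(-\imath\la_{jk})}
\in L^2(s_\ell\,d\la),\qquad
e^\theta U_+\Psi=\frac{T_1\hat\Psi}{\prod_{k\ge2}\Gamma(-\imath\la_{1k})}.
$$
By symmetry, for every $\Phi\in L^2$,
\begin{equation}\label{form}
\<\Phi,e^{x_+}\Psi\>=\ell\,\<U_+\Phi,e^\theta U_+\Psi\> .
\end{equation}
Taking $\Phi=\Psi$ shows that $V_+$ is isometric.

Next consider $\int\overline{T_1\hat\Psi}\;T_2\hat\Psi\,s_\ell\,d\la$. Its
integrand extends to an entire function. Shift $\la_1\to\la_1+\imath/2$ and
$\la_2\to\la_2-\imath/2$. Up to a positive constant the integral becomes
$$
\int\bigl|\hat\Psi\bigl(\la+\tfrac\imath2(\ee_1+\ee_2)\bigr)\bigr|^2\,
\frac{\sinh\pi\la_{12}}{\la_{12}+\imath}\,
\prod_{k\ge3}\cosh\pi\la_{1k}\cosh\pi\la_{2k}\;
s_{\ell-2}(\la_3,\dots,\la_\ell)\,d\la .
$$
The real part is nonnegative. Expanding $\|\sum T_j\hat\Psi\|^2$ we conclude that
$$
\ell\,\|e^\theta U_+\Psi\|^2\le\|e^{x_+}\Psi\|^2 .
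$$
The function $G(\zeta)=\sqrt\ell\,e^{\zeta\theta}U_+e^{-\zeta x_+}\Psi$ is
holomorphic and bounded for $0\le\Re\zeta\le1$. Its norm equals
$\sqrt\ell\,\|\Psi\|$ for $\Re\zeta=0$, and is at most $\|\Psi\|$ for
$\Re\zeta=\frac12$ and $\Re\zeta=1$. By the three lines theorem
$\|G(\zeta)\|\le\ell^{|\Re\zeta-1/2|}\|\Psi\|$. Now
$G'(\frac12)=(\theta V_+-V_+x_+)\Psi$, and Cauchy's estimate on the circle of
radius $1/(2+\log\ell)$ gives \eqref{walleq} $\Box$

The second estimate corresponds to the classical fact that the Lyapunov
exponent in the Thouless formula is nonnegative.

\begin{prop}\label{thouless}
Let $\la_0\in\R$ and $y>1/2$, and put
$$
\Lambda_I=x_{c+1}-x_{b-1}+\sum_{k=1}^\ell\log\bigl((\la_k-\la_0)^2+y^2\bigr).
$$
Then for $\Psi\in\CD$ one has
$\<\Psi,e^{-\Lambda_I/2}\Psi\>\le C_y\|a_-\Psi\|\,\|a_+\Psi\|$, where $C_y$
depends only on $y$.
\end{prop}

\pf By Fatou's lemma we may take $\Psi\in C_c^\infty$. Let
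$z=\la_0-\imath y$. The function $\chi(\la)=(\la-z)/|\la-z|$ extends from $\R$
to a bounded holomorphic function on $|\Im\la|\le\frac12$. We have
$$
\prod_k\frac1{|\la_k-z|}=\prod_k\chi(\la_k)\,
\sum_j\frac{1}{(\la_j-z)\prod_{k\ne j}\la_{kj}} .
$$
Integrate this against $\overline{\hat\Phi}\,\hat\Psi\,s_\ell$ with
$\Phi\in C_c^\infty$. Replace the sum by $\ell$ times its first term and shift
$\la_1\to\la_1+\imath/2$. The result is bounded in absolute value by
$$
C_y\int\bigl|\hat\Phi(\la-\tfrac\imath2\ee_1)\bigr|\,
\bigl|\hat\Psi(\la+\tfrac\imath2\ee_1)\bigr|
\prod_{k\ge2}\frac{\cosh\pi\la_{1k}}\pi\;\frac{s_{\ell-1}}{2\pi}\,d\la
\;\le\;C_y\|e^{-x_-/2}\Phi\|\,\|e^{x_+/2}\Psi\| .
$$
Here we used $|\Gamma(\frac12+\imath s)|^{-2}=\pi^{-1}\cosh\pi s$ and the
isometry of $V_\pm$. It remains to replace the pair $\Phi,\Psi$ by
$e^{x_{b-1}/2}\Psi$, $e^{-x_{c+1}/2}\Psi$ $\Box$

\subsection{Balance law}

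For a continuous operator $O:\CD\to L^2$ let $\dot O$ be the form
$$
\dot O(\Phi,\Psi)=\imath\<H\Phi,O\Psi\>-\imath\<\Phi,OH\Psi\> .
$$
We write $\equiv$ between two forms on $\CD$ if their difference is bounded by
\begin{equation}\label{bt}
C\log\ell\,\sum_\sm\|\sm\Phi\|\,\sum_\sm\|\sm\Psi\| .
\end{equation}
Here $\sm$ runs over the monomials in $p_j,a_j$ of degree at most $d$ that are
located within distance $d$ of the ends of $I$. The constants $C,d$ may depend
on the polynomials involved, but not on $\ell$, $b$ or $N$.

Put $\nabla g(\la)=-\imath\bigl(g(\la+\frac\imath2)-g(\la-\frac\imath2)\bigr)$.
On functions of several variables $\nabla$ acts in the first one. For a function
$M(\la,\mu)$ let $M^+=M$ and $M^-(\la,\mu)=M(\mu,\la)$, and define
\begin{equation}\label{F}
\CF^\pm[M](\Phi,\Psi)=\Bigl\<V_\pm a_\pm\Phi,\;
\sum_{k\ge2}\nabla M^\pm(\la_1,\la_k)\,V_\pm a_\pm\Psi\Bigr\> .
\end{equation}
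The definition of $V_\pm$ gives
\begin{equation}\label{inter}
V_\pm a_\pm Q_g(I)=\Bigl(g(\la_1\pm\tfrac\imath2)+\sum_{k\ge2}g(\la_k)\Bigr)
V_\pm a_\pm .
\end{equation}
Applying this to powers of $1+H_I$, we see that \eqref{F} is continuous on $\CD$
whenever $\nabla M^\pm$ has polynomial growth.

Fix a real polynomial $f$ and put $M_f(\la,\mu)=f(\la)K(\la-\mu)$. Define an
operator $D$ by its action on $\hat\Psi$:
$$
D=\sum_j\Bigl(\imath f(\la_j)\frac\partial{\partial\la_j}+\frac\imath2f'(\la_j)
+f(\la_j)\sum_{k\ne j}\psi(\imath\la_{jk})\Bigr).
$$
The poles at $\la_j=\la_k$ cancel in pairs. The operator is symmetric, because
$\frac12\partial_j\log s_\ell=\sum_{k\ne j}\Im\psi(\imath\la_{jk})$.

\begin{lem}\label{D}
1. With a sum over finitely many monomials in $p_j,a_j$, depending on $\ell$,
\begin{equation}\label{linear}
\|(D-Q_f(I)\bar x)\Psi\|\le C_\ell\sum_\sm
\Bigl\|\Bigl(1+\sum_{b\le j<c}|r_j|\Bigr)^{9/8}\sm\Psi\Bigr\| .
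\end{equation}
In particular $D$ extends from $C_c^\infty$ to $\CD$.

\noindent 2. One has
\begin{equation}\label{Ddot}
\dot D\equiv Q_{\la f}(I)+x_-J_f^-(I)-x_+J^+_f(I)+\CF^-[M_f]-\CF^+[M_f].
\end{equation}
\end{lem}

\pf 1. In the spectral variables $\bar x=\imath\ell^{-1}\sum_j\partial_j$. Put
$Y_j=\imath\partial_j-\bar x-\sum_{k\ne j}\psi(-\imath\la_{jk})$. Then
$$
D-Q_f(I)\bar x=\sum_jf(\la_j)Y_j+\tfrac\imath2Q_{f'}(I)+
\sum_{j\ne k}M_f(\la_j,\la_k).
$$
The last two terms are multiplications of polynomial growth. By symmetry it
suffices to estimate $f(\la_1)Y_1\hat\Psi$. Division by
$\prod_k\Gamma(-\imath\la_{1k})$ turns $Y_1\hat\Psi$ into $YU_+\Psi$, where
$Y=\theta-\bar x$ is self-adjoint on $\mathfrak H$.

Suppose first that $|x_j-\bar x|\le R$ for $j\in I$ on the support of $\Psi$,
with $R\ge1$. Proposition \ref{wall} gives
$\|e^{\pm Y/2}U_\pm\Psi\|\le e^{R/2}\|\Psi\|$. Applying this to $(1+H_I)^m\Psi$,
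we may insert any polynomial weight on the left. The functions
$e^{-Y/2}U_+\Psi$ and $e^{-Y/2}U_-\Psi$ differ by the factor
$\prod_k\Gamma(\frac12+\imath\la_{1k})/\Gamma(-\frac12-\imath\la_{1k})$, which
has polynomial growth. Hence, for some $m$,
$$
\|e^{|Y|/2}U_+\Psi\|\le Ce^{R/2}\|(1+H_I)^m\Psi\| .
$$
Since $Y^2\le2R^2+Ce^{|Y|-R}$, we get
$\|YU_+\Psi\|\le CR\,\|(1+H_I)^m\Psi\|$. Commuting a power of $1+H_I$ through
$Y$ gives the same bound for $f(\la_1)YU_+\Psi$, with a larger $m$. A dyadic
partition of unity in the variables $x_j-\bar x$ now yields \eqref{linear}.

2. By continuity we may take $\Phi,\Psi\in C_c^\infty$. Clearly
$\imath[H_I,D]=Q_{\la f}(I)$, so only the terms $a_\pm^2$ of $H$ remain. Let $O$
be $D$, or $Q_g(I)$ with real $g$. Then $U_\pm O=O^\pm U_\pm$ with $O^\pm$
symmetric on $\mathfrak H$. For $O=D$, conjugation by the Gamma factors gives
$$
D^\pm=\tfrac12\bigl(f(\la_1)\theta+\theta f(\la_1)\bigr)
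+\sum_{k\ge2}M_f^\pm(\la_1,\la_k)+D',
$$
where $D'$ acts only on $\la_2,\dots,\la_\ell$. The coefficients are holomorphic
for $|\Im\la_1|<1$. By \eqref{form} and its mirror image,
$$
\<a_\pm^2\Phi,O\Psi\>=\bigl\<V_\pm a_\pm\Phi,\;
O^\pm|_{\la_1\to\la_1\pm\imath/2}\,V_\pm a_\pm\Psi\bigr\> .
$$
Subtracting the adjoint identity we obtain, in the sense of forms,
$$
\imath[a_\pm^2,O]=\mp\,a_\pm V_\pm^*(\nabla O^\pm)V_\pm a_\pm .
$$
In particular
\begin{equation}\label{current}
J_g^\pm(I)=a_\pm V_\pm^*\,\nabla g(\la_1)\,V_\pm a_\pm .
\end{equation}
For $O=D$ we get $\mp\CF^\pm[M_f]$ together with the term
$$
\mp\tfrac12\<\nabla f\,V_\pm a_\pm\Phi,\theta V_\pm a_\pm\Psi\>
\mp\tfrac12\<\theta V_\pm a_\pm\Phi,\nabla f\,V_\pm a_\pm\Psi\> .
$$
By \eqref{current}, $\|\nabla f\,V_\pm a_\pm\Phi\|^2$ is the expectation of the
local operator $J^\pm_g(I)$ with $\nabla g=(\nabla f)^2$. So by \eqref{walleq},
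replacing $\theta V_\pm$ by $V_\pm x_\pm$ produces an error of the form
\eqref{bt}. What is left is
$\mp\frac12(x_\pm J_f^\pm+J_f^\pm x_\pm)\equiv\mp x_\pm J^\pm_f$ $\Box$

For a polynomial $M(\la,\mu)=\sum_\alpha f_\alpha(\la)g_\alpha(\mu)$ introduce
the local operators
\begin{equation}\label{R}
R_j(f,M)=p_jq_{f,j}+r_jJ_{f,j}-q_{\la f,j}+\sum_\alpha
\bigl(q_{g_\alpha,j+1}J_{f_\alpha,j}-J_{g_\alpha,j}q_{f_\alpha,j}\bigr).
\end{equation}
The next statement says that their sum over a block is nearly a time derivative
when $M$ is close to $M_f$.

\begin{prop}\label{balance}
There is an operator $C_I:\CD\to L^2$, bounded by an expression like the right
side of \eqref{linear}, such that
\begin{equation}\label{balanceeq}
\sum_{j\in I}R_j(f,M)\equiv\dot C_I+\CF^+[M-M_f]-\CF^-[M-M_f].
\end{equation}
\end{prop}

\pf Let $q^I_{g,j}=Q_g[b,j]-Q_g[b,j-1]$ and
$$
B=\sum_{j\in I}\Bigl(x_j\,q^I_{f,j}+\sum_\alpha Q_{g_\alpha}[b,j]\,q^I_{f_\alpha,j}\Bigr),
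\qquad C_I=B-D .
$$
Since $\sum_jq_{f,j}^I=Q_f(I)$, the bound on $C_I$ follows from \eqref{linear}.

Write $J^\pm_g=J_g^\pm(I)$. By \eqref{Jpm} and summation by parts, the time
derivative of $\sum x_jq^I_{f,j}$ is
$$
\sum_{j\in I}p_jq^I_{f,j}+\sum_{b\le j<c}r_jJ^+_f[b,j]+x_-J_f^--x_+J_f^+
+\sum_{b\le j<c}r_j\bigl(J_f^--J_f^-[b,j]\bigr).
$$
Similarly, the time derivative of $\sum_jQ_{g_\alpha}[b,j]\,q^I_{f_\alpha,j}$ is
$$
\sum_{j\in I}\dot Q_{g_\alpha}[b,j]\,q^I_{f_\alpha,j}
+Q_{g_\alpha}(I)\dot Q_{f_\alpha}(I)
-\sum_{b\le j<c}q^I_{g_\alpha,j+1}\dot Q_{f_\alpha}[b,j].
$$
For all but boundedly many $j$ near $b$ we have $q^I_{g,j}=q_{g,j}$,
$J^-_g[b,j]=J_g^-$ and $J_g^+[b,j]=J_{g,j}$. By Lemma \ref{local} every $r_j$
above multiplies an operator divisible by $a_j^2$, and $|r_j|a_j\le2(1+a_j^2)$.
Thus the exceptional terms are of the form \eqref{bt}, and
$$
\dot B\equiv\sum_{j\in I}R_j(f,M)+Q_{\la f}(I)+x_-J_f^--x_+J_f^+
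+\sum_\alpha\bigl(J^-_{g_\alpha}Q_{f_\alpha}(I)-Q_{g_\alpha}(I)J^+_{f_\alpha}\bigr).
$$
By \eqref{inter}, \eqref{current} and Lemma \ref{local}, the last sum is
$\equiv\CF^-[M]-\CF^+[M]$. Subtract \eqref{Ddot} $\Box$

\section{Macroscopic states and the hydrodynamic limit}

In this section we describe the limiting evolution and state the main result.
We use two classical representations of the kernel:
\begin{equation}\label{K}
K(\la)=2\psi(1)+2\int_0^\infty\frac{1-\cos s\la}{e^s-1}\,ds
=\E\log\bigl((\la+\eta)^2+\tfrac14\bigr).
\end{equation}
Here $\eta$ is a random variable with density $\frac\pi2\cosh^{-2}\pi s$, so that
$\E\,e^{z\eta}=(z/2)/\sin(z/2)$.

\begin{de}
A macroscopic state $Z=(X,\rho)$ consists of an integrable function $X$ on
$(0,1)$ and a measurable family of probability measures $\rho_u$ on $\R$ with
$\iint|\la|\,\rho_u(d\la)\,du<\infty$. States that agree for almost all $u$ are
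identified. The state is admissible if it has a representative for which
$$
\phi(u,\la)=X(u)+\int_0^u\!\!\int K(\la-\mu)\,\rho_v(d\mu)\,dv
$$
is nondecreasing in $u$ for every $\la$. We denote by $\sM_Z$ and $n_Z$ the
images of $\rho_u(d\la)\,du$ under $(u,\la)\mapsto(u,X(u),\la)$ and
$(u,\la)\mapsto(\la,\phi(u,\la))$ respectively.
\end{de}

\begin{prop}\label{unique}
An admissible state $Z$ is determined by $n_Z$.
\end{prop}

\pf Let $Z,Z'$ be admissible with the same measure $n$. Fix $u$, and let
$\nu\le n$ be the image of the restriction of $\rho_v(d\la)\,dv$ to $v\le u$. By
monotonicity $\nu=n$ on $\{(\la,y):y<\phi(u,\la)\}$ and $\nu=0$ on
$\{y>\phi(u,\la)\}$. The analogous measure $\nu'$ satisfies $0\le\nu'\le n$, so
$$
\int\bigl(y-\phi(u,\la)\bigr)\,d(\nu'-\nu)\ge0 .
$$
Add the same inequality with $Z$ and $Z'$ interchanged. The measure
$\sigma=\int_0^u(\rho'_v-\rho_v)\,dv$ has total mass zero, so $X(u)$ and $X'(u)$
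drop out. By \eqref{K},
$$
0\le\iint K(\la-\mu)\,\sigma(d\la)\sigma(d\mu)
=-2\int_0^\infty\Bigl|\int e^{\imath s\la}\sigma(d\la)\Bigr|^2\frac{ds}{e^s-1}.
$$
Hence $\sigma=0$ for every $u$, that is $\rho=\rho'$.

For fixed $\la$ and $y$ the sets $\{u:\phi(u,\la)\le y\}$ and
$\{u:\phi'(u,\la)\le y\}$ are nested. Since $n_Z=n_{Z'}$, they have the same
conditional measure for almost every $\la$. Taking rational $y$ we get
$\phi=\phi'$ almost everywhere with respect to $\rho_u(d\la)\,du$. Therefore
$X=X'$ $\Box$

We read off the macroscopic state of the chain as follows. Let
$L=\lfloor\sqrt N\rfloor$. Mark the sites $kL$, $1\le k\le N/L$, and let $I_k$
be the block of $L-1$ sites between the marked sites $kL$ and $(k+1)L$. The
positions of the marked particles and the rapidities of all the blocks commute.
Their joint measurement in the state
$$
\Psi_t=e^{-\imath NtH}\Psi^N
$$
defines a random measure on $[0,1]\times\R^2$:
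\begin{equation}
\sM^N_t=\frac1N\sum_k\ \sum_{\text{rapidities $\la$ of $I_k$}}
\delta_{(kL/N,\;x_{kL}/N,\;\la)} .
\end{equation}
We write $\xi_j=x_j/N$, $\<O\>_t=\<\Psi_t,O\Psi_t\>$ and
$\avg_j=N^{-1}\sum_j$, and set $a_0=a_N=0$.

\begin{te}\label{main}
Let $\Psi^N\in\CD$ be unit vectors satisfying the following conditions.

\noindent 1. For every $d$,
$\ \sup_N\avg_j\<p_j^{2d}+a_j^{2d}+\xi_j^{2d}\>_0<\infty$.

\noindent 2. The measures $\sM_0^N$ converge weakly in probability to
$\sM_{Z_0}$. The function $X_0$ is bounded, and the measure
$\bar\rho=\int_0^1\rho_{0,u}\,du$ satisfies
$\int e^{\eps|\la|}d\bar\rho<\infty$ for some $\eps>0$.

\noindent Then $Z_0$ is admissible. For every $t\ge0$ there is a unique
admissible state $Z_t=(X_t,\rho_t)$ such that
\begin{equation}\label{free}
n_{Z_t}\ \text{is the image of}\ n_{Z_0}\ \text{under}\
(\la,y)\mapsto(\la,y+t\la),
\end{equation}
and $\sM^N_t\to\sM_{Z_t}$ weakly in probability. Moreover, for every polynomial
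$g$ and every $u\in[0,1]$,
\begin{equation}\label{charges}
\Bigl\|\Bigl(\frac1N\sum_{j\le uN}q_{g,j}
-\int_0^u\!\!\int g\,d\rho_{t,v}\,dv\Bigr)\Psi_t\Bigr\|\longrightarrow0 .
\end{equation}
\end{te}

\begin{rem}\rm
The law \eqref{free} is the integrated form of \eqref{GHD}. Suppose that $X$ and
the density $\rho$ are $C^1$, that $\rho$ and its derivatives decay uniformly
exponentially in $\la$, and that $\partial_u\phi>0$. Put $h=\int_0^u\rho\,dv$. By
\eqref{free}, for each $\la$ the function $h$ is constant on the level curves of
$\phi-t\la$. Hence
$$
\partial_th+w\rho=0,\qquad w\,\partial_u\phi=\la-\partial_t\phi .
$$
The first relation gives the continuity equation and $\int w\rho\,d\la=0$. Since
$\partial_u\phi=\partial_uX+K*\rho$ and $\partial_t\phi=\partial_tX-K*(w\rho)$,
the second relation is the collision rate ansatz. Integrating it against $\rho$
gives $\partial_tX=\int\la\rho\,d\la$.
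\end{rem}

\begin{ex}\rm
Let $X_0$ be continuous and piecewise $C^1$ on $[0,1]$. Let $v$ and $\beta$ be
piecewise continuous with $\inf\beta>0$. Theorem \ref{main} applies to
$$
\Psi^N={\rm const}\cdot\prod_j\exp\Bigl(\imath v(\tfrac jN)x_j
-\beta(\tfrac jN)\cosh\bigl(x_j-NX_0(\tfrac jN)\bigr)\Bigr).
$$
Condition 1 is clear. By Lemma \ref{local} and independence, all moments of
$\sM_0^N$ converge in probability to constants. It remains to show that the
$2n$-th moment in $\la$ is at most $C^nn!^2$. By Lemma \ref{local},
$q_{\la^{2n},j}\le Q_{\la^{2n}}(I)\le(2H_I)^n$ with $I=[j-n,j]$. By Cauchy's
estimates, a word of length $d$ in $p,e^{\pm x}$ has expectation at most $C^dd!$
in the state $e^{\imath vx-\beta\cosh x}$. So a word containing the terms of
$H_I$ with multiplicities $n_i$, where $\sum n_i=n$, has expectation at most
$C^n\prod n_i!^2$. There are $n!/\prod n_i!$ such words and at most $8^n$ choices
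of the $n_i$. This gives $\<H_I^n\>_0\le C^nn!^2$.
\end{ex}

\section{Proof of the hydrodynamic limit}

In this section the hypotheses of Theorem \ref{main} are in force. We fix
$T\ge0$, and all estimates are uniform in $0\le t\le T$.

\subsection{A priori bounds}

\begin{lem}\label{moments}
1. Let $Y_1,\dots,Y_s$ be among the operators $p_j,a_j,\xi_j$. Every monomial
$\sm$ in them of degree at most $d$ satisfies
$$
\|\sm\Psi\|^2\le C_{s,d}\Bigl(\|\Psi\|^2+\sum_i\|Y_i^d\Psi\|^2\Bigr),
\qquad\Psi\in\CD .
$$
2. For every $d$ one has $\avg_j\<p_j^{2d}+a_j^{2d}+\xi_j^{2d}\>_t\le C_d$.
\end{lem}

\pf 1. Let $\mu_d$ be the largest of the norms $\|\sm\Psi\|$ with
$\deg\sm\le d$. Reordering a monomial produces monomials of lower degree in the
same operators. For an exponent vector $\alpha$ of total degree $d$ put
$F(\alpha)=\|Y^\alpha\Psi\|^2$. If $\alpha_i,\alpha_k>0$ with $i\ne k$, then
reordering and the Cauchy--Schwarz inequality give
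$$
F(\alpha)\le\tfrac12F(\alpha+\ee_i-\ee_k)+\tfrac12F(\alpha-\ee_i+\ee_k)+E,
\qquad E=C\mu_d\mu_{d-1}.
$$
So $F(\alpha)+E\sum\alpha_i^2$ is maximal at a pure power. Hence
$\mu_d^2\le\max_i\|Y_i^d\Psi\|^2+C\mu_d\mu_{d-1}$, and the claim follows by
induction on $d$.

2. We may assume that $d$ is a power of two. For commutative polynomials write
$F\succeq G$ if $F-G$ is a sum of squares. We have
$(\CL^{2k})_{jj}\succeq(\CL^k)_{jj}^2$, and $F\succeq G\succeq0$ implies
$F^2\succeq G^2$. Therefore
$$
(\CL^{2d})_{jj}\succeq(p_j^2+a_j^2+a_{j-1}^2)^d\succeq p_j^{2d}+a_j^{2d}.
$$
By Lemma \ref{local}, $Q_{\la^{2d}}[1,N]$ is thus the sum of
$\sum_j(p_j^{2d}+a_j^{2d})$, a nonnegative operator, and a sum over sites of
local terms of degree less than $2d$. Put
$\Sigma_d=1+\avg_j\<p_j^{2d}+a_j^{2d}\>_t$. By part 1,
$$
\Sigma_d\le 1+N^{-1}\<Q_{\la^{2d}}[1,N]\>_t+C(\Sigma_d\Sigma_{d-1})^{1/2}.
$$
The charge is conserved and is $O(N)$ at $t=0$. Since
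$\Sigma_{d-1}\le C\Sigma_d^{1-1/d}$, this bounds $\Sigma_d$. Finally,
$$
\frac d{dt}\<\xi_j^{2d}\>_t=2d\,\Re\<\xi_j^{2d-1}p_j\>_t
\le C\<1+\xi_j^{2d}+p_j^{2d}\>_t ,
$$
and Gronwall's lemma applies $\Box$

Call an operator {\it tame} if it is a linear combination of monomials in
$p_j,a_j,\xi_j,r_ja_j$, at arbitrary sites, with the degrees and the sum of the
absolute values of the coefficients bounded uniformly in $N$. Tame operators
form a $*$-algebra. For $Y=p_j,a_j,\xi_j$ and any $k$, Lemma \ref{moments} gives
$\<Y^{2d}\>_t\le\<Y^{2dk}\>_t^{1/k}\le(CN)^{1/k}$. Hence
\begin{equation}\label{tame}
\|O\Psi_t\|\le C_\eps N^\eps\qquad\text{for tame $O$ and every $\eps>0$}.
\end{equation}

Put $h_{g,j}=N^{-1}Q_g[1,j]$ for real $g$, and consider the monomials and averages
\begin{equation}\label{slow}
G_j=t^s\,h_{g_1,j}\cdots h_{g_r,j}\,\xi_j^k,\qquad \sA=\avg_jG_j\,q_{f,j}.
\end{equation}
A {\it slow observable} $S_j$ is a fixed polynomial in such $G_j$, $\sA$ and
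their adjoints. It is tame, and by locality $N[S_j,O]$ is tame for tame $O$.

Let $O'=\partial_tO+\imath N[H,O]$. Then $\xi_j'=p_j$, $h_{g,j}'=-J_{g,j}$ and
$q_{f,j}'=N(J_{f,j-1}-J_{f,j})$. Summation by parts gives
$\sA'=\avg_j\bigl(G_j'q_{f,j}+N(G_{j+1}-G_j)J_{f,j}\bigr)$. Recall that
$J_{f,j}$ is divisible by $a_j^2$. So, up to $N^{-1}$ times a tame operator,
\begin{equation}\label{chain}
\sA'=\avg_j\Bigl(\frac{\partial G_j}{\partial t}q_{f,j}
+\frac{\partial G_j}{\partial\xi}\bigl(p_jq_{f,j}+r_jJ_{f,j}\bigr)
+\sum_i\frac{\partial G_j}{\partial h_{g_i}}
\bigl(q_{g_i,j+1}J_{f,j}-J_{g_i,j}q_{f,j}\bigr)\Bigr).
\end{equation}
In particular $S_j'$ is tame for every slow observable.

Large gaps $r_j$ are not excluded, but they are rare. Indeed,
$$
\sum_j|\xi_{j+1}-\xi_j|\le\xi_N-\xi_1+4\avg_ja_j ,
$$
and the right side is tame. Let $j'$ depend on $j$ with $|j'-j|\le L'$, where
$L'\ge1$. Then $\avg_j\<(\xi_j-\xi_{j'})^4\>_t\le C_\eps N^\eps L'/N$. Commuting
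$\xi_j-\xi_{j'}$ through tame operators $O_j$ and using the Cauchy--Schwarz
inequality, we get
\begin{equation}\label{gaps}
\avg_j\|(\xi_j-\xi_{j'})O_j\Psi_t\|^2\le C_\eps N^\eps(L'/N)^{1/2}.
\end{equation}

Consequently slow observables can be replaced by classical random variables. For
$kL\le j<(k+1)L$ make the substitutions
\begin{equation}\label{classical}
\xi_j\to\xi_{kL},\qquad h_{g,j}\to\int_{u<kL/N}g(\la)\,d\sM_t^N,\qquad
\avg_jG_jq_{f,j}\to\int G\,f(\la)\,d\sM^N_t .
\end{equation}
The first is controlled by \eqref{gaps}. By Lemma \ref{local} the other two
produce errors equal to $N^{-1/2}$ times tame operators. So all moments of slow
observables, averaged over $j$, change by $o(1)$.

In particular the moments of $\sM^N_t$ have bounded expectations. Also
$\int g\,d\sM^N_t$ has asymptotically the same moments as the conserved quantity
$h_{g,N}$. Using condition 2 at $t=0$, we find for every polynomial $g$ that
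\begin{equation}\label{total}
\int g(\la)\,d\sM^N_t\longrightarrow\int g\,d\bar\rho
\qquad\text{in every $L^p$, $p<\infty$, uniformly in $t$}.
\end{equation}

\subsection{One-block estimate}

For a slow observable put
$$
\|S\|=\limsup_N\,\sup_t\bigl(\avg_j\|S_jS_j^*\Psi_t\|^2\bigr)^{1/4}.
$$
This is finite by \eqref{classical}. For a function $F(\la,\mu)$ let
$\|F\|_\eps$ be the supremum of $|F|\,e^{-\eps(|\la|+|\mu|)}$ over the pairs in
which one variable is real and the other lies in the strip $|\Im|\le\frac12$. For
a function of one variable the supremum is taken over the strip.

\begin{prop}\label{oneblock}
There are $\eps_0>0$ and $C$ such that, for every slow observable $S$, real
polynomial $f$ and polynomial $M$,
$$
\limsup_N\Bigl|\int_0^T\avg_j\<S_jR_j(f,M)\>_t\,dt\Bigr|
\le C\,\|S\|\,\|M-M_f\|_{\eps_0}.
$$
\end{prop}

\pf We let first $N\to\infty$ and then $\ell\to\infty$. Put $I=[b,b+\ell-1]$ and
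$\Phi=S_b^*\Psi_t$. By \eqref{tame} and \eqref{gaps} the integrand equals
$$
\avg_b\,\ell^{-1}\sum_{j\in I}\<\Phi,R_j(f,M)\Psi_t\>+o(1).
$$
We insert \eqref{balanceeq} and estimate the three kinds of terms.

Let $\sm$ be a monomial as in \eqref{bt}. Then
$\|\sm\Phi\|^2=\<\sm^*\sm\Psi_t,S_bS_b^*\Psi_t\>+o(1)$, so by Lemma \ref{moments}
\begin{equation}\label{mPhi}
\avg_b\|\sm\Phi\|^2\le C\|S\|^2+o(1),
\end{equation}
where $C$ depends only on the degree of $\sm$. The errors \eqref{bt} therefore
contribute $O(\ell^{-1}\log\ell)$.

Next we have
$$
N\dot C_I(\Phi,\Psi_t)=\frac d{dt}\<\Phi,C_I\Psi_t\>-\<(S_b')^*\Psi_t,C_I\Psi_t\> .
$$
Since $r_j=N(\xi_{j+1}-\xi_j)$, Proposition \ref{balance} and \eqref{gaps} give
$\avg_b\|C_I\Psi_t\|\le C_{\ell,\eps}N^{9/8-1/4+\eps}$. By \eqref{tame} the time
integral of $\avg_b\dot C_I(\Phi,\Psi_t)$ tends to zero.

It remains to treat $\CF^\pm[F]$ with $F=M-M_f$. Take the distribution of
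$(\la_1,\la_2)$ in the vector $V_\pm a_\pm\Psi_t$, average it over $b$ and
integrate it over $t$. Call the resulting finite measure $\Pi^\pm$. By symmetry in
$\la_2,\dots,\la_\ell$ and by \eqref{mPhi}, the contribution of $\CF^\pm[F]$ is at
most
\begin{equation}\label{last}
\bigl(C\|S\|+o(1)\bigr)\Bigl(\int|\nabla F^\pm|^2\,d\Pi^\pm\Bigr)^{1/2}.
\end{equation}
We claim that
\begin{equation}\label{Pi}
\limsup_\ell\,\limsup_N\int(\la_1^{2n}+\la_2^{2n})\,d\Pi^\pm\le C^{n+1}(2n)! .
\end{equation}

The polynomial $g(\la)=\E(\la+\eta)^{2n+1}/(2n+1)$ satisfies $\nabla g=\la^{2n}$.
For large $\ell$, by \eqref{current},
$$
\int\la_1^{2n}\,d\Pi^+=\int_0^T\avg_c\<J_{g,c}\>_t\,dt
=\avg_c\bigl(\<h_{g,c}\>_0-\<h_{g,c}\>_T\bigr).
$$
By \eqref{classical} and \eqref{total} this is asymptotically at most
$2\|g\|_{L^2(\bar\rho)}$. The latter is at most $C^{n+1}(2n)!$, because $\bar\rho$
and $\eta$ have exponential moments. For $\Pi^-$ use $Q_g[b,N]$ in place of
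$Q_g[1,c]$.

For the second variable, \eqref{inter} and \eqref{current} give
$$
(\ell-1)\int\la_2^{2n}\,d\Pi^\pm
\le\int_0^T\avg_b\|a_\pm^2\Psi_t\|\,\|Q_{\la^{2n}}(I)\Psi_t\|\,dt+C_n .
$$
We have $Q_{\la^{2n}}(I)^2\le\ell\,Q_{\la^{4n}}(I)$. By Lemma \ref{local} and
\eqref{total},
$$
\limsup_N\avg_b\<Q_{\la^{4n}}(I)\>_t\le\ell\int\la^{4n}d\bar\rho+C_n .
$$
So the double limit of $\int\la_2^{2n}d\Pi^\pm$ is at most
$C\|\la^{2n}\|_{L^2(\bar\rho)}$. This proves \eqref{Pi}.

Finally,
$|\nabla F^\pm|^2\le C\|F\|_{\eps_0}^2(\cosh4\eps_0\la_1+\cosh4\eps_0\la_2)$. The
left side has polynomial growth. So, after doubling $C$, the inequality remains
true with $\cosh$ replaced by a Taylor polynomial of sufficiently high degree.
For small $\eps_0$, \eqref{Pi} then bounds the double limit of \eqref{last} by
$C\|S\|\,\|F\|_{\eps_0}$ $\Box$

\subsection{Free transport}

Decrease $\eps_0$ so that $\int e^{2\eps_0|\la|}d\bar\rho<\infty$.

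\begin{lem}\label{approx}
Let $0<\eps\le\eps_0$. For every $\delta>0$ there is a polynomial
$P(\la,\mu)=\sum_\alpha f_\alpha(\la)g_\alpha(\mu)$ with real $f_\alpha,g_\alpha$
such that
$$
\|P(\la,\mu)-K(\la-\mu)\|_\eps\le\delta,\qquad
\sum_\alpha\|f_\alpha\|_\eps\,\|g_\alpha\|_{L^2(\bar\rho)}\le C_\eps ,
$$
where $C_\eps$ does not depend on $\delta$.
\end{lem}

\pf In the first formula \eqref{K} write
$$
1-\cos s(\la-\mu)=(1-\cos s\la)+\cos s\la\,(1-\cos s\mu)-\sin s\la\,\sin s\mu .
$$
For each of the three products, both norms in the statement are at most
$C\min(s^2,1)e^{s/2}$. This is integrable against $(e^s-1)^{-1}ds$. So we may
replace the integral by a finite Riemann sum.

It remains to approximate $e^{\imath s\la}$ by polynomials in the norm
$\|\cdot\|_\eps$. Let $\nu$ be a complex measure on the strip with
$\int e^{\eps|\la|}d|\nu|<\infty$ that annihilates polynomials. The function
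$\int e^{\imath s\la}d\nu$ is holomorphic for $|\Im s|<\eps$ and has zero Taylor
series at the origin, so it vanishes. The Hahn--Banach theorem concludes the
proof $\Box$

\noindent{\it Proof of Theorem \ref{main}}: Fix a real polynomial $f_0$ and an
integer $m\ge1$. For a kernel $P$ and a measure $\sM$ in the variables
$(u,\xi,\la)$ put
$$
\mathcal A^P_t(\sM)=\int f_0(\la)\Bigl(\xi-t\la+
\int_{u'<u}P(\la,\la')\,\sM(du',d\xi',d\la')\Bigr)^m\sM(du,d\xi,d\la).
$$
Note that $\mathcal A_t^K(\sM_Z)=\int f_0(\la)(y-t\la)^m\,dn_Z$.

Take $P$ from Lemma \ref{approx} with $\eps=\eps_0/(m+1)$. Expand
$$
F=f_0(\la)\Bigl(\xi-t\la+\sum_\alpha f_\alpha(\la)h_{g_\alpha}\Bigr)^m
$$
into terms $G\,f(\la)$, and let $\sA$ be the sum of the corresponding averages
\eqref{slow}. Under \eqref{classical} it becomes $\mathcal A^P_t(\sM_t^N)$. In the
same way expand $\partial_\xi F=\sum_\beta G^\beta f^\beta(\la)$. We have
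$\partial_tF=-\la\,\partial_\xi F$ and
$\partial F/\partial h_{g_\alpha}=f_\alpha\,\partial_\xi F$. So by \eqref{chain}
and \eqref{R}, up to $N^{-1}$ times a tame operator,
$$
\sA'=\sum_\beta\avg_jG^\beta_j\,R_j(f^\beta,f^\beta P).
$$

Let $\gamma=\mathcal A^P_0(\sM_{Z_0})$. Conditions 1 and 2 give
$\|(\sA-\gamma)\Psi_0\|\to0$. Also
$$
\frac d{dt}\|(\sA-\gamma)\Psi_t\|^2=2\Re\<(\sA-\gamma)^*\sA'\>_t .
$$
Apply Proposition \ref{oneblock} to $S^\beta_j=(\sA-\gamma)^*G_j^\beta$. We obtain
$$
\limsup_N\E\bigl(\mathcal A^P_T(\sM^N_T)-\gamma\bigr)^2
\le C\sum_\beta\|S^\beta\|\,\|f^\beta(P-K)\|_{\eps_0}.
$$

To estimate $\|S^\beta\|$ use \eqref{classical}. Each factor $h_g$ is bounded by
$(\int g^2d\sM^N_t)^{1/2}$, which tends to $\|g\|_{L^2(\bar\rho)}$ by
\eqref{total}. The moments of $\xi$ are bounded by Lemma \ref{moments}. With Lemma
\ref{approx} and the Cauchy--Schwarz inequality, this bounds the limiting moments
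of $\mathcal A^P_t(\sM^N_t)$ independently of $\delta$. Hence
$\|S^\beta\|\le C\prod\|g_\alpha\|_{L^2(\bar\rho)}$, the product being over the
factors $h_{g_\alpha}$ of $G^\beta$. Over the same factors,
$\|f^\beta(P-K)\|_{\eps_0}\le C\delta\prod\|f_\alpha\|_\eps$. Summing over $\beta$
we get
\begin{equation}\label{conserve}
\limsup_N\E\bigl(\mathcal A^P_T(\sM^N_T)-\mathcal A^P_0(\sM_{Z_0})\bigr)^2\le C\delta ,
\end{equation}
with $C$ independent of $\delta$.

The random measures $\sM_T^N$ and their moments are tight. Let $\sM$ be a
subsequential limit. By Skorokhod's representation we may assume almost sure
convergence, including that of integrals of continuous functions of polynomial
growth. The $u$-marginal of $\sM$ is Lebesgue measure. Its $\la$-marginal is
$\bar\rho$, by \eqref{total} and because $\bar\rho$ is determined by its moments.

Fix rational $\la_0$ and $y>\frac12$. By Proposition \ref{thouless}, Lemma
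\ref{moments} and Markov's inequality, with probability tending to one
$\Lambda_{I_k}\ge-6\log N$ for all $k$. Sum over consecutive blocks and divide by
$N$. In the limit we find that, almost surely,
$$
\xi'-\xi+\int_{u\le v\le u'}\log\bigl((\la-\la_0)^2+y^2\bigr)\,\sM(dv,d\xi'',d\la)\ge0
$$
for all points $(u,\xi)$, $(u',\xi')$ with $u<u'$ in the support of the
$(u,\xi)$-marginal of $\sM$. By continuity this holds for all real $\la_0$ and for
$y=\frac12$. By the second formula \eqref{K} it then holds with $K(\la-\la_0)$ in
place of the logarithm. A monotone subset of the plane is a graph outside
countably many values of $u$. So $\sM=\sM_Z$ for a random admissible state $Z$.
Taking $T=0$ shows that $Z_0$ is admissible.

Now pass to the limit in \eqref{conserve} by Fatou's lemma, first in $N$ and then
as $\delta\to0$. Almost surely,
$$
\int f_0(\la)(y-T\la)^m\,dn_Z=\int f_0(\la)\,y^m\,dn_{Z_0}
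$$
for all monomials $f_0$ and all $m\ge1$. For $m=0$ this holds by \eqref{total}.
The measure $n_{Z_0}$ has an exponential moment, so it is determined by its
moments. Thus $Z$ satisfies \eqref{free} at time $T$.

By Proposition \ref{unique} the state $Z=Z_T$ is deterministic and does not depend
on the subsequence. Hence $\sM^N_T\to\sM_{Z_T}$ in probability. Formula
\eqref{charges} follows from \eqref{classical} and the moment bounds $\Box$

\end{document}
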